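\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\bW}{\mathbf W}\newcommand{\bw}{\mathbf w}\newcommand{\bx}{\mathbf x}
\newcommand{\dd}{\,\mathrm d}\newcommand{\eps}{\varepsilon}\newcommand{\Id}{\mathrm{Id}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Regularization by noise for rough paths of arbitrary roughness, and its dependence on the lift}
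\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elliptic rough differential equations with a drift of H\"older--Besov regularity $\kappa$. The driver is a geometric rough path above a locally non-deterministic Gaussian process of any index $H\in(0,\frac12]$, such as fractional Brownian motion. We find the threshold for path-by-path well-posedness and show that it depends on the lift. It is $\kappa>1-\frac1{2H}$ for adapted lifts in finite Wiener chaos, which allows distributional drifts of any order when $H$ is small. It is $\kappa>0$ for general adapted lifts, and $\kappa>0\vee(1-\frac1{4H})$ for all lifts at once. In each case the solutions form a flow of diffeomorphisms. We prove that uniqueness fails at the last two thresholds. In particular, an adapted change of the L\'evy area of Brownian motion can destroy uniqueness for a bounded continuous drift. The proofs use no Malliavin calculus.
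\end{abstract}

\maketitle

\section{Introduction}

This article concerns the equation
\begin{equation}\label{eq:main}
\mathrm dx_t=b(t,x_t)\dd t+\sigma(x_t)\dd\bW_t,\qquad t\in[0,1],
\end{equation}
where $\sigma$ is smooth and elliptic and $\bW$ is a geometric rough path above a Gaussian process $W$ of regularity $H\le\frac12$. We ask how singular $b$ can be if \eqref{eq:main} is to have a unique solution for almost every realization of the noise.

The additive case is well understood. Davie \cite{Da07} strengthened the theorem of Veretennikov \cite{Ve} to path-by-path uniqueness for bounded drifts and Brownian noise. For fractional Brownian motion, Catellier and Gubinelli \cite{CG} found the condition $b\in\cC^\kappa$ with $\kappa>1-\frac1{2H}$; see also \cite{GG,BLM}. It holds for every $H$, so a rough enough noise regularizes a distribution of any order. Hess-Childs and Rowan \cite{HR} showed that below this exponent there are time-dependent drifts in the plane for which nearby trajectories separate instantly.

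Less is known for multiplicative noise. Davie \cite{Da11} treated bounded drifts and Brownian motion. Catellier and Duboscq \cite{CD} combined a flow transform with Malliavin calculus for Gaussian rough paths. For the canonical lift of fractional Brownian motion, $H>\frac14$, they obtained $\kappa>0\vee(\frac32-\frac1{2H})$. Dareiotis and Gerencs\'er \cite{DG} obtained $\kappa>0$ for $H\in(\frac13,\frac12]$ and any adapted lift. Dareiotis, Gerencs\'er, L\^e and Ling \cite{DGLL} reached the additive exponent, with strong existence and pathwise uniqueness, for the canonical lift and $H\in(\frac13,\frac12)$. To our knowledge there is no result for general elliptic $\sigma$ when $H\le\frac14$, and no uniqueness result for distributional drifts when $H\le\frac13$.

The very rough regime, where regularization should be strongest, is thus the one left out. In that regime the canonical construction of the lift diverges \cite{CQ}; see also \cite{CF}. Lifts still exist \cite{LV,Un,NT}, but one has to be chosen. So two questions arise together: does a multiplicative noise regularize for every $H$, and does the answer depend on the lift? We answer both in the affirmative, with sharp exponents.

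Our starting point is the flow transform of \cite{RS,CD}, which turns \eqref{eq:main} into an ordinary differential equation with an oscillating vector field. We estimate this field one frequency at a time. Near the time scale on which the noise crosses one wavelength, the driftless flow is a Gaussian vector plus a much smaller remainder, and the thresholds reflect what that remainder can do.

\subsection{Obstacles and outline}

Section \ref{sec:rde} is deterministic. It gives a criterion for the existence of a $C^1$ flow that only involves a grid of initial conditions. No moments of the Jacobian are required, which matters because they are not available for general lifts. Uniqueness follows from the flow by van Kampen's argument, brought to this subject by Shaposhnikov \cite{Sh}.

Section \ref{sec:gauss} contains two Gaussian estimates, and Section \ref{sec:adapted} applies them to adapted lifts. Freezing the coefficients over one short step, as in \cite{DR,DG}, gains one derivative. To gain more, we expand the flow and the drift to high order. For a lift in finite chaos, each term is a polynomial times an oscillating function of a Gaussian vector, and its conditional mean is negligible. This replaces the Malliavin calculus of \cite{CD,DGLL} and puts no restriction on $H$.

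Section \ref{sec:all} treats arbitrary lifts, by extending the perturbation argument of \cite{CG} to controlled paths. Section \ref{sec:proof} proves well-posedness. Section \ref{sec:sharp} constructs counterexamples, in which the L\'evy area acts as a control that brings the solution into resonance with the drift. Appendix \ref{app} constructs adapted lifts.

The results are summarized below; Theorems \ref{thm:main} and \ref{thm:sharp} are the precise statements.

\begin{theorem*}
Let $H\in(0,\frac12]$, let $W$ satisfy \eqref{eq:lnd}, let $\sigma$ be elliptic and let $b\in L^\infty\cC^\kappa$. Almost surely, \eqref{eq:main} has a unique solution from every initial time and point, and the solutions form a flow of $C^1$ diffeomorphisms, in each of the following cases:
\begin{enumerate}
\item[(i)] $\bW$ is an adapted lift in finite Wiener chaos and $\kappa>1-\frac1{2H}$;
\item[(ii)] $\bW$ is any adapted lift and $\kappa>0$;
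\item[(iii)] $\bW$ is any lift at all and $\kappa>0\vee(1-\frac1{4H})$. Here the null set depends neither on the lift nor on $\sigma$.
\end{enumerate}
In dimension $d\ge2$, statements {\rm(ii)} and {\rm(iii)} are false when $\kappa$ equals the threshold.
\end{theorem*}

Case (i) covers the canonical lift for $H>\frac14$ and the Nualart--Tindel lift \cite{NT} for every $H<\frac12$. Its exponent cannot be lowered, by \cite{HR}. Case (ii) extends \cite{DG} to all $H$, and the counterexample shows that the endpoint $\kappa=0$ left open there is false for general adapted lifts. By (iii), the range $H\le\frac14$, in which there is no canonical lift, is exactly the range in which every lift regularizes every H\"older drift. The drifts in our counterexamples depend on time, like those of \cite{HR}. We do not prove sharpness among autonomous drifts.

\subsection{Notation and standing assumptions}

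We write $w_{s,t}=w_t-w_s$ and $\tau=t-s$, and $[\,\cdot\,]_\nu$ is the $\nu$-H\"older seminorm in time. Throughout, $W$ is a continuous centered Gaussian process in $\RR^d$ with $W_0=0$ and completed natural filtration $(\cF_t)$. We set $\EE_s=\EE[\,\cdot\,|\cF_s]$ and assume that
\begin{equation}\label{eq:lnd}
\EE|W_{s,t}|^2\le C\tau^{2H},\qquad \operatorname{Cov}(W_t|\cF_s)\ge c\,\tau^{2H}\,\Id\qquad(0\le s<t\le1).
\end{equation}
Fractional Brownian motion satisfies \eqref{eq:lnd}. The norm of $L^m(\Omega)$ is $\|\cdot\|_m$.

A coefficient $\sigma\in C_b^\infty(\RR^d;\RR^{d\times d})$ is \emph{elliptic} if $\sigma^{-1}$ is bounded. The drift is deterministic, with spatial Littlewood--Paley decomposition $b=\sum_{j\ge0}b_j$. For $j\ge1$ the spectrum of $b_j(t,\cdot)$ lies in $\mathcal A_j=\{2^{j-1}\le|\xi|\le2^{j+1}\}$. We write $b\in L^\infty\cC^\kappa$ if the $b_j$ are jointly measurable and $\sup_{t,x}|b_j|\le C2^{-j\kappa}$. A \emph{block sequence} is a uniformly bounded sequence of deterministic measurable functions $f_j(t,x)$, $j\ge1$, with spatial spectrum in $\mathcal A_j$. By Bernstein's inequality, $2^{-j|\alpha|}\partial^\alpha f_j$ is then a block sequence too.

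The letters $C,c$ denote deterministic constants. The letter $K$ denotes finite constants that may also depend on the sample path, the lift and $\sigma$. None of them depends on the running indices, times or points.

\section{Rough equations with a singular drift}\label{sec:rde}

\subsection{Lifts and driftless flows}

\begin{definition}
A \emph{lift} of a path $w$ is a family $\bw_{s,t}=(1,\bw^{(1)}_{s,t},\bw^{(2)}_{s,t},\dots)$ of group-like tensor series that satisfies Chen's relation, $\bw^{(1)}_{s,t}=w_{s,t}$, and
\begin{equation}\label{eq:lift}
|\bw^{(k)}_{s,t}|\le K_{k,\gamma}\,\tau^{k\gamma}\qquad\text{for all }k\ge1,\ \gamma<H.
\end{equation}
A random lift $\bW$ of $W$ is \emph{adapted} if $\bW_{s,t}$ is $\cF_t$-measurable. It is a \emph{chaos lift} if, in addition, for each $k$ the coordinates of the $\bW^{(k)}_{s,t}$ all lie in one finite sum of Wiener chaoses of $W$.
\end{definition}

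By Lyons' extension theorem \cite{Ly}, the levels $k>1/H$ are limits of polynomials of fixed degree in the lower levels. A finite sum of chaoses is closed under convergence in probability \cite[Chapter 6]{Ja}, so only the levels $k\le1/H$ need to be checked. Chaos lifts always exist, by Lemma \ref{lem:ext}. They satisfy
\begin{equation}\label{eq:moments}
\|\bW^{(k)}_{s,t}\|_m\le C_{k,\gamma,m}\,\tau^{k\gamma}\qquad(\gamma<H,\ m<\infty).
\end{equation}
Indeed, in a finite sum of chaoses all $L^m$ norms are equivalent \cite[Chapter 5]{Ja}. By the Paley--Zygmund inequality they are therefore controlled by a fixed quantile, and \eqref{eq:lift} bounds this quantile.

Let $\varphi_{s,t}$ be the flow of $\mathrm dx=\sigma(x)\dd\bw$, and $\varphi_t=\varphi_{0,t}$. Regard the columns $\sigma_i$ as differential operators. For a word $I=(i_1,\dots,i_k)$ let $\sigma_I=\sigma_{i_1}\cdots\sigma_{i_k}\mathrm{id}$, and let $\bw^I$ be the corresponding coordinate of $\bw^{(k)}$. We use the following standard facts; see \cite[Chapters 10, 11]{FV}, applied to the flow together with its derivatives. The maps $\varphi_{s,t}$ are smooth diffeomorphisms, and for all $m\ge0$, $N\ge1$ and $\gamma<H$,
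\begin{equation}\label{eq:euler}
\sup_y\Big|D^m\Big(\varphi_{s,t}(y)-y-\sum_{1\le|I|\le N}\sigma_I(y)\bw^I_{s,t}\Big)\Big|\le K\tau^{(N+1)\gamma}.
\end{equation}
The tuple
\[
J_{s,t}(y)=\big(D\varphi_{s,t}(y),\ (D\varphi_{s,t}(y))^{-1},\ D^2\varphi_{s,t}(y)\big)
\]
is bounded with all its derivatives in $y$, and is $\gamma$-H\"older in $t$ uniformly in $y$.

\subsection{The flow transform}

Put $v_j(t,x)=D\varphi_t(x)^{-1}b_j(t,\varphi_t(x))$, so that $|D^kv_j|\le K2^{j(k-\kappa)}$. The following notion of solution is that of \cite[Section 2.4]{CD}, with a weaker requirement on the remainder.

\begin{definition}\label{def:sol}
Suppose that $\cT_{s,t}(x)=\sum_j\int_s^tv_j(r,x)\dd r$ converges locally uniformly. A \emph{solution} of \eqref{eq:main} is a path $x_t=\varphi_t(\theta_t)$ with $\theta$ continuous and
\begin{equation}\label{eq:nly}
\theta_{s,t}=\cT_{s,t}(\theta_s)+o(\tau)\qquad\text{uniformly in }s.
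\end{equation}
The equation is \emph{well posed} if the series converges, there is exactly one solution from every initial time and point, and the solutions form a flow of $C^1$ diffeomorphisms. We also require that the flows with drifts $\sum_{j\le n}b_j$ converge to this flow locally uniformly, together with their first derivatives.
\end{definition}

\begin{remark}\label{rem:davie}
Let $b$ be bounded and continuous in $x$, uniformly in $(t,x)$. Then \eqref{eq:nly} is the integral equation $\theta_{s,t}=\int_s^tD\varphi_r(\theta_r)^{-1}b(r,\varphi_r(\theta_r))\dd r$. It is also equivalent to
\begin{equation}\label{eq:davie}
x_t=\varphi_{s,t}(x_s)+\int_s^tb(r,x_r)\dd r+o(\tau),
\end{equation}
which by \eqref{eq:euler} is Davie's usual notion of solution. To see this, note that $x_t-\varphi_{s,t}(x_s)=\varphi_t(\theta_t)-\varphi_t(\theta_s)=(D\varphi_s(\theta_s)+o(1))\theta_{s,t}$. Hence either condition makes $\theta$ Lipschitz, and $D\varphi_s(\theta_s)\cT_{s,t}(\theta_s)=\int_s^tb(r,x_r)\dd r+o(\tau)$.
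\end{remark}

We call \emph{test field} a sequence
\begin{equation}\label{eq:test}
F_j(r,x)=\chi(x)\,q\big(J_{0,r}(x)\big)\,f_j\big(r,\varphi_r(x)\big),
\end{equation}
where $\chi\in C_b^\infty$, $q$ is a polynomial and $(f_j)$ is a block sequence. It satisfies $|F_j|\le K$ and $|DF_j|\le K2^j$. For $k\in\{0,1\}$, each component of $2^{j(\kappa-k)}D^k(\chi v_j)$ is a finite sum of test fields, whose block sequences depend only on $b$.

\subsection{A deterministic criterion}

Fix $\nu\in(\frac12,1)$, $\delta>0$, $C_0>0$ and an integer $M\ge C_0+\delta+1$. Let $V_j(t,x)$, $j\ge0$, be measurable vector fields that vanish for $x$ outside a fixed ball and satisfy $\sup_t\|V_j(t)\|_{C^2}\le L2^{C_0j}$. Let $\Theta^n_{s,t}$ be the flow of $\sum_{j\le n}V_j$, and set
\[
\cV^n_{s,t}(x)=\sum_{j\le n}\int_s^tV_j(r,x)\dd r,\qquad I_j(\theta)=\Big[\int_0^\cdot DV_j(r,\theta_r)\dd r\Big]_\nu .
\]
Consider the two conditions
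\begin{align}
\Big[\int_0^\cdot V_j(r,x)\dd r\Big]_\nu+I_j(x)&\le L2^{-\delta j}&&(j\ge0,\ x\in\RR^d),\label{eq:A}\\
I_j\big(\Theta^n_{0,\cdot}(x)\big)&\le L\sqrt n\,2^{-\delta j}&&(n\ge1,\ j\le n,\ x\in2^{-Mn}\ZZ^d).\label{eq:B}
\end{align}

\begin{lemma}\label{lem:apriori}
Under \eqref{eq:A}, $|\Theta^n_{s,t}(x)-x-\cV^n_{s,t}(x)|\le CL^2\tau^{2\nu}$, with $C=C(\nu,\delta,d)$.
\end{lemma}

\begin{proof}
We have $\|\cV^n_{s,t}\|_{C^1}\le CL\tau^\nu$. For a trajectory $\theta$, the sewing lemma \cite[Lemma 4.2]{FH} gives
\[
|\theta_{s,t}-\cV^n_{s,t}(\theta_s)|\le CL[\theta]_{\nu,[s,t]}\tau^{2\nu}.
\]
If $L\tau^\nu\le c$, this yields $[\theta]_{\nu,[s,t]}\le CL$, and the claim follows. Otherwise split $[s,t]$ into at most $C(L\tau^\nu)^{1/\nu}$ such intervals. On each of them $\theta$ moves by at most $C$, and $1/\nu<2$.
\end{proof}

\begin{theorem}\label{thm:crit}
Assume \eqref{eq:A} and \eqref{eq:B}, and let $\cV=\lim\cV^n$. Then $\Theta^n$ and $D\Theta^n$ converge uniformly, and the limit $\Theta$ is a flow of $C^1$ diffeomorphisms. Its trajectories are exactly the continuous paths with $\theta_{s,t}=\cV_{s,t}(\theta_s)+o(\tau)$ uniformly.
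\end{theorem}

\begin{proof}
Constants may now depend on $L$. Clearly
\begin{equation}\label{eq:Ilip}
|I_j(\theta)-I_j(\theta')|\le C2^{C_0j}\|\theta-\theta'\|_\infty,
\end{equation}
and the same holds on any interval $[0,T]$. Along the trajectory issued from $x$, the derivative $D\Theta^n_{s,t}$ is the propagator of $\mathrm dU=\mathrm dA^{n,x}\,U$, where
\[
A^{n,x}_t=\sum_{j\le n}\int_0^tDV_j\big(r,\Theta^n_{0,r}(x)\big)\dd r .
\]
We use the standard estimates for linear Young equations \cite{FV,FH}. If $[A]_\nu\le Q$, the propagator and its inverse are bounded by $C\exp(CQ^{1/\nu})$, and they are Lipschitz functions of $A$ on this set.

\emph{Step 1: from the grid to all points.} Put $Q_n=2L\sqrt n\sum_j2^{-\delta j}$ and $G_n=C\exp(CQ_n^{1/\nu})$. Since $\nu>\frac12$, we have $G_n=2^{o(n)}$. The function $Q(T)=\sup_x[A^{n,x}]_{\nu,[0,T]}$ is continuous and vanishes at $0$, because the $A^{n,x}$ are Lipschitz uniformly in $x$.

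Suppose that $Q(T)\le Q_n$. Then $\Theta^n_{0,t}$ is $G_n$-Lipschitz for $t\le T$. Comparing $x$ with the nearest grid point, we find on $[0,T]$, for $j\le n$,
\begin{equation}\label{eq:weak}
I_j\big(\Theta^n_{0,\cdot}(x)\big)\le L\sqrt n\,2^{-\delta j}+CG_n2^{C_0j-Mn}\le\tfrac32L\sqrt n\,2^{-\delta j},
\end{equation}
provided that $n\ge n_0$, where $n_0$ does not depend on $T$. Hence $Q(T)\le\frac34Q_n$. By continuity, $Q(1)\le Q_n$. So for $n\ge n_0$, \eqref{eq:weak} holds on $[0,1]$ for every $x$, and all the maps $\Theta^n_{s,t}$ are $G_n$-Lipschitz.

\emph{Step 2: convergence.} Let $m\ge n\ge n_0$ and $\tau_n=2^{-\delta n/\nu}$. If $\tau\le\tau_n$, Lemma \ref{lem:apriori} and \eqref{eq:A} give $\|\Theta^m_{s,t}-\Theta^n_{s,t}\|_\infty\le C\tau_n^{2\nu}$. For general $s<t$, take a partition $(t_i)$ into at most $2/\tau_n$ such intervals, and telescope the maps $\Theta^n_{t_i,t}\circ\Theta^m_{s,t_i}$. This gives
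\begin{equation}\label{eq:cauchy}
\|\Theta^m_{s,t}-\Theta^n_{s,t}\|_\infty\le CG_n\tau_n^{2\nu-1}\le C2^{-\delta'n},\qquad\delta'=\frac{\delta(2\nu-1)}{2\nu}.
\end{equation}

\emph{Step 3: a uniform bound.} Fix an integer $M'\ge(C_0+\delta)/\delta'$. Given $n\ge n_0$ and $j\le n$, put $m=n\wedge(n_0\vee M'j)$. Apply \eqref{eq:weak} at level $m$ and, if $m<n$, apply \eqref{eq:Ilip} and \eqref{eq:cauchy}. We obtain
\[
I_j\big(\Theta^n_{0,\cdot}(x)\big)\le C\sqrt m\,2^{-\delta j}+C2^{(C_0-\delta'M')j}\le C\sqrt{j+1}\,2^{-\delta j}.
\]
This bound is summable in $j$, and each term of $A^{n,x}$ converges as $n\to\infty$. So $A^{n,x}$ converges in $\nu$-H\"older norm, uniformly in $x$. Hence $D\Theta^n_{0,t}$ and its inverse converge uniformly, and the limits $\Theta_{0,t}$ are bi-Lipschitz $C^1$ diffeomorphisms. The same follows for $\Theta_{s,t}=\Theta_{0,t}\circ\Theta_{0,s}^{-1}$.

\emph{Step 4: existence and uniqueness.} Lemma \ref{lem:apriori} passes to the limit, so the trajectories of $\Theta$ are solutions. If $\theta$ is any solution and $s<t\le T$, then
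\[
|\Theta_{t,T}(\theta_t)-\Theta_{s,T}(\theta_s)|\le C|\theta_t-\Theta_{s,t}(\theta_s)|=o(\tau).
\]
Thus $t\mapsto\Theta_{t,T}(\theta_t)$ is constant, that is, $\theta_T=\Theta_{s,T}(\theta_s)$.
\end{proof}

\section{Two Gaussian estimates}\label{sec:gauss}

In Sections \ref{sec:gauss}--\ref{sec:all} we fix $\eps\in(0,\frac18)$ and use the scales
\[
\lambda=2^j,\qquad h=\lambda^{-(1-\eps)/H},\qquad\gamma=(1-\eps)H.
\]
They satisfy
\begin{equation}\label{eq:scales}
\lambda h^H=\lambda^\eps,\qquad\lambda^{-1}\le h^\gamma\le\lambda^{-1+2\eps},\qquad\lambda h^{2\gamma}\le\lambda^{-1+4\eps}.
\end{equation}
Since $\eps$ is arbitrary, it will be enough to prove estimates with a loss $\lambda^{C\eps}$, where $C$ depends only on $H$.

\begin{lemma}\label{lem:smooth}
Let $(f_j)$ be a block sequence, $r\in[h,1]$ and $u=r-h$. Let $y\in\RR^d$ and $S\in\RR^{d\times d}$ be $\cF_u$-measurable with $|S^{-1}|\le L$, and let $P$ have chaos degree at most $D$. Then, for every $p>0$,
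\[
\big|\EE_u[f_j(r,y+SW_{u,r})P]\big|\le C_{p,D,L}\,\lambda^{-p}\,(\EE_uP^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $W_r=\EE_uW_r+\Sigma^{1/2}Z$, where $Z$ is a standard Gaussian vector independent of $\cF_u$ and $\Sigma\ge ch^{2H}\Id$. Conditioning on a Gaussian subspace does not increase the chaos degree. Therefore
\[
\EE[P\,|\,\cF_u,Z]=\sum_{|\alpha|\le D}P_\alpha\mathsf H_\alpha(Z),
\]
where the $\mathsf H_\alpha$ are the orthonormal Hermite polynomials, the $P_\alpha$ are $\cF_u$-measurable, and $\sum P_\alpha^2\le\EE_uP^2$.

Given $\cF_u$, we have $f_j(r,y+SW_{u,r})=g(Z)$ with $g$ bounded. By \eqref{eq:scales}, the spectrum of $g$ lies outside the ball of radius $R=c\lambda^\eps/L$. The product of $\mathsf H_\alpha$ and the Gaussian density is a Schwartz function. We may remove its frequencies below $R/2$ by a smooth cutoff without changing its integral against $g$. What remains has $L^1$ norm $O(R^{-p'})$ for every $p'$.
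\end{proof}

The next lemma is a version of the martingale decomposition that underlies \cite{Da07,CG,Le}.

\begin{lemma}\label{lem:mart}
Let $Z$ be a measurable adapted process, $h\le s<t\le1$ and $m\ge2$. Then
\[
\Big\|\int_s^t(Z_r-\EE_{r-h}Z_r)\dd r\Big\|_m\le C\sqrt{m\,h\tau}\,\sup_{r\in[s,t]}\|Z_r\|_m .
\]
\end{lemma}

\begin{proof}
For $\tau\le h$ this is trivial. Otherwise let $D_r$ be the integrand, extended by zero, and write the integral as $\int_0^h\sum_kD_{s+\rho+kh}\dd\rho$. For each $\rho$ the sum consists of at most $2\tau/h$ martingale differences. These satisfy $\|\sum D\|_m^2\le(m-1)\sum\|D\|_m^2$ by \cite{Rio}.
\end{proof}

\section{Averaged fields for adapted lifts}\label{sec:adapted}

In this section $\bW$ is an adapted lift. We set $a=\frac1{2H}$ if it is a chaos lift and $a=1$ otherwise, so that always $a\le\frac1{2H}$.

\begin{lemma}\label{lem:approx}
Let $q$ be a polynomial and $(f_j)$ a block sequence. For $r\in[h,1]$ and $u=r-h$, put $\Gamma_r(y)=q(J_{u,r}(y))f_j(r,\varphi_{u,r}(y))$. There are adapted random fields $G_r(y)$ and processes $B_j(r)\ge0$ such that:
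\begin{enumerate}
\item $|G_r(y)|\le C$;
\item almost surely, $\sup_{r,y}|\Gamma_r(y)-G_r(y)|\le K\lambda^{-a+4\eps}$ for all $j$;
\item $|\EE_uG_r(y)|\le B_j(r)$ for every $\cF_u$-measurable $y$, and $\EE B_j(r)\le C_p\lambda^{-p}$ for every $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a general adapted lift, take $G_r(y)=q(\Id,\Id,0)f_j(r,y+\sigma(y)W_{u,r})$. By \eqref{eq:euler} the error is at most $K(h^\gamma+\lambda h^{2\gamma})$, which gives (2). Lemma \ref{lem:smooth} with $P=1$ gives (3).

For a chaos lift, fix an integer $N\ge2a+2$. By \eqref{eq:scales}, both $(\lambda h^{2\gamma})^N$ and $\lambda h^{(N+1)\gamma}$ are at most $\lambda^{-a}$. Let $R(y)=\sum_{2\le|I|\le N}\sigma_I(y)\bW^I_{u,r}$, so that $|R|\le Kh^{2\gamma}$. By \eqref{eq:euler} and Taylor's formula,
\[
f_j(r,\varphi_{u,r}(y))=\sum_{i<N}\frac1{i!}D^if_j\big(r,y+\sigma(y)W_{u,r}\big)R(y)^{\otimes i}+O(K\lambda^{-a}).
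\]
Up to the same error, $q(J_{u,r}(y))$ is a polynomial in $(\bW^I_{u,r})_{|I|\le N}$ whose coefficients are bounded deterministic functions of $y$. This follows from \eqref{eq:euler} and the truncated Neumann series for the inverse Jacobian. Hence, up to $O(K\lambda^{-a})$, $\Gamma_r(y)$ is a finite sum of terms
\begin{equation}\label{eq:terms}
g(y)\,\tilde f_j\big(r,y+\sigma(y)W_{u,r}\big)\,P_r,\qquad P_r=\lambda^i\prod_l\bW^{I_l}_{u,r},\quad\sum_l|I_l|\ge2i .
\end{equation}
Here $g$ is bounded and deterministic, and $(\tilde f_j)$ is a block sequence. The variables $P_r$ have bounded chaos degree, and $\|P_r\|_2\le C$ by \eqref{eq:moments} and \eqref{eq:scales}.

Let $E_r$ be the event that $|\bW^{(k)}_{u,r}|\le h^{k\gamma}$ for all $k\le N$. Define $G_r(y)$ as $\mathbf 1_{E_r}$ times the sum of the terms \eqref{eq:terms}. On $E_r$ we have $|P_r|\le1$, which gives (1).

Now use \eqref{eq:lift} and \eqref{eq:moments} with an exponent in $(\gamma,H)$. The first shows that, almost surely, $E_r$ holds for all $r$ once $j$ is large, which gives (2). The second shows that $\PP(E_r^c)\le C_p\lambda^{-p}$ for every $p$. By Lemma \ref{lem:smooth}, (3) holds with
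\[
B_j(r)=C\sum_P\Big(\inf_{p\in\mathbb N}C_p\lambda^{-p}\,(\EE_uP_r^2)^{1/2}+\EE_u\big[|P_r|\mathbf 1_{E_r^c}\big]\Big).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:adapted}
Let $(F_j)$ be a test field, let $(\theta^i)_{i\ge2}$ be continuous adapted processes, and let $\eps>0$. Almost surely, for all $i$, $j$ and $s<t$,
\[
\Big|\int_s^tF_j(r,\theta^i_r)\dd r\Big|\le K\Big(\sqrt{\log i}+[\theta^i]_{H+1/2}\Big)\,2^{-j(a-\eps)}\,\tau^{1/2}.
\]
\end{proposition}

\begin{proof}
An interval of length $\rho\le h\wedge\tau$ contributes at most $K\sqrt{h\tau}$, and $\sqrt h\le\lambda^{-a(1-\eps)}$. So we may assume that $s,t\in h\ZZ\cap[h,1]$. Put $u=r-h$. Replacing $\theta^i_r$ by $\theta^i_u$ changes the integral by at most
\[
K\lambda h^{H+1/2}[\theta^i]_{H+1/2}\,\tau=K\lambda^\eps\sqrt h\,[\theta^i]_{H+1/2}\,\tau .
\]

Since $\varphi_r=\varphi_{u,r}\circ\varphi_u$, the chain rule expresses $F_j(r,\theta^i_u)$ as a finite sum of terms $c_r\Gamma_r(y_r)$, with $\Gamma$ as in Lemma \ref{lem:approx}. Here $y_r=\varphi_u(\theta^i_u)$ and $c_r$ are $\cF_u$-measurable, and $|c_r|\le K$ uniformly in $i,j,r$. Replacing $\Gamma$ by $G$ costs $K\lambda^{-a+4\eps}\tau$. It therefore suffices to estimate, for each integer $L$, the integral of
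\[
Z_r=c_r\mathbf 1_{\{|c_r|\le L\}}G_r(y_r).
\]
This process is bounded by $CL$. Lemma \ref{lem:mart}, applied for all $m$, gives
\[
\PP\Big(\Big|\int_s^t(Z_r-\EE_{r-h}Z_r)\dd r\Big|>C_L\,z\sqrt{h\tau}\Big)\le2e^{-z^2}.
\]
Take $z^2=2\log i+3\log(1/h)$. These probabilities are then summable over $i$, $j$ and the at most $h^{-2}$ pairs $(s,t)$. By the Borel--Cantelli lemma, the centered integrals are bounded by $K\sqrt{(\log i+j)h\tau}$.

Finally, the integral of $|\EE_{r-h}Z_r|$ is at most $L\int_h^1B_j(r)\dd r$, whatever $i$ is. By Markov's inequality and the Borel--Cantelli lemma, this is at most $Kh\le K\sqrt{h\tau}$.
\end{proof}

\section{Averaged fields for arbitrary lifts}\label{sec:all}

An arbitrary lift carries no probabilistic information, so the random input must involve $W$ alone. For a block sequence $(f_j)$, put
\[
T_{s,t}(y,S)=\int_s^tf_j(r,y+SW_{s,r})\dd r,\qquad\omega(\tau)=\tau\wedge\lambda^\eps\sqrt{h\tau}.
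\]

\begin{lemma}\label{lem:frozen}
Almost surely, for every $L$ there is $K$ such that, for all $j$, all $s<t$ and all $(y,S)$ with $|y|,|S|,|S^{-1}|\le L$,
\[
|T_{s,t}|+\lambda^{-1}|\partial_yT_{s,t}|+\lambda^{-1}\tau^{-\gamma}|\partial_ST_{s,t}|\le K\omega(\tau).
\]
\end{lemma}

\begin{proof}
Each component has the form $\int_s^t\tilde f_j(r,y+SW_{s,r})P_r\dd r$, where $(\tilde f_j)$ is a block sequence and $P_r$ is $1$ or a component of $\tau^{-\gamma}W_{s,r}$. The bound $K\tau$ is immediate, so let $\tau\ge h$.

For $r\ge s+h$, Lemma \ref{lem:smooth} shows that the conditional mean of the integrand given $\cF_{r-h}$ is $O(h)$ in every $L^m$. By Lemma \ref{lem:mart}, the integral has $L^m$ norm at most $C_m\sqrt{h\tau}$.

On the compact set of parameters $(s,t,y,S)$, the integral is $\gamma$-H\"older with constant $K\lambda^C$. So it is determined up to $Kh$ by its values on a net with at most $C\lambda^{C'}$ points. Markov's inequality with $m\eps>C'+1$ and the Borel--Cantelli lemma conclude the proof.
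\end{proof}

\begin{proposition}\label{prop:all}
Let $a=1\wedge\frac1{4H}$ and let $(f_j)$ be a block sequence. The following holds outside a null set that depends only on $(f_j)$. For every lift of $W$, every elliptic $\sigma$, every test field \eqref{eq:test} built on $(f_j)$, and all $\eps,L>0$, there is $K$ such that
\[
\Big|\int_s^tF_j(r,\theta_r)\dd r\Big|\le K2^{-j(a-\eps)}\tau^{1/2}
\]
for all $j$, all $s<t$ and all paths $\theta$ with $|\theta_0|+[\theta]_1\le L$.
\end{proposition}

\begin{proof}
We work on the event of Lemma \ref{lem:frozen} for all rational $\eps$, and we may assume that $j$ is large. Put $X_r=\varphi_r(\theta_r)$, $S_r=\sigma(X_r)$ and $g_r=\chi(\theta_r)q(J_{0,r}(\theta_r))$. These paths are bounded. By \eqref{eq:euler} and $2\gamma<1$,
\[
|S_{s,t}|+|g_{s,t}|\le K\tau^\gamma,\qquad|X_{s,t}-S_sW_{s,t}|\le K\tau^{2\gamma}.
\]

First let $\tau\le\sqrt h$, and put $\Xi_{s,t}=g_sT_{s,t}(X_s,S_s)$. If $u$ is the midpoint of $[s,t]$, then
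\[
\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}=g_sT_{u,t}(X_s+S_sW_{s,u},S_s)-g_uT_{u,t}(X_u,S_u).
\]
For large $j$, the segment from $S_s$ to $S_u$ consists of uniformly invertible matrices. So Lemma \ref{lem:frozen} bounds this difference by $K\omega(\tau)(\tau^\gamma+\lambda\tau^{2\gamma})$. Moreover, $\Xi_{s,t}$ differs from the integral by at most $K\lambda\tau^{1+\gamma}$, so its Riemann sums converge to the integral. Repeated bisection gives
\[
\Big|\int_s^tF_j(r,\theta_r)\dd r-\Xi_{s,t}\Big|\le K\tau\sum_{\rho=2^{-i}\tau,\ i\ge0}\frac{\omega(\rho)}\rho\big(\rho^\gamma+\lambda\rho^{2\gamma}\big).
\]
By \eqref{eq:scales}, the terms with $\rho\le h$ add up to at most $C\lambda^{-1+4\eps}$. There are $O(j)$ other terms. For these $\lambda\rho^\gamma\ge1$, so each is at most $2\lambda^{1+\eps}\sqrt h\,\rho^{2\gamma-1/2}$. This expression is monotone in $\rho$. It is at most $2\lambda^{-1+5\eps}$ at $\rho=h$, and at most $2\lambda^{3\eps}h^{1/4}$ at $\rho=\sqrt h$. Since $h^{1/4}=\lambda^{-(1-\eps)/(4H)}$, we obtain
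\[
\Big|\int_s^tF_j(r,\theta_r)\dd r\Big|\le K\big(\lambda^\eps\sqrt{h\tau}+\lambda^{-a+C\eps}\tau\big)\qquad(\tau\le\sqrt h).
\]
This is the claim for such $\tau$. If $\frac12\sqrt h\le\tau\le\sqrt h$, the right-hand side is at most $K\lambda^{-a+C\eps}\tau$. Longer intervals are unions of intervals of this kind.
\end{proof}

\section{Well-posedness}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $H\in(0,\frac12]$, assume \eqref{eq:lnd}, and let $b\in L^\infty\cC^\kappa$.
\begin{enumerate}
\item[(i)] If $\kappa>1-\frac1{2H}$, then for every chaos lift and every elliptic $\sigma$, equation \eqref{eq:main} is almost surely well posed.
\item[(ii)] If $\kappa>0$, the same holds for every adapted lift.
\item[(iii)] If $\kappa>0\vee(1-\frac1{4H})$, then almost surely \eqref{eq:main} is well posed for all lifts of $W$ and all elliptic $\sigma$ simultaneously.
\end{enumerate}
In cases {\rm(i)} and {\rm(ii)} the solutions are adapted.
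\end{theorem}

\begin{proof}
Let $a$ be $\frac1{2H}$, $1$ and $1\wedge\frac1{4H}$ in the three cases. The hypothesis reads $2\delta:=\kappa+a-1>0$, and we may assume that $\kappa<1$. Interpolating a bound $2^{-j(a-\eps)}\tau^{1/2}$ with the trivial bound $\tau$ gives
\begin{equation}\label{eq:interp}
2^{-2j(1-\nu)(a-\eps)}\tau^\nu,\qquad\nu\in[\tfrac12,1].
\end{equation}
Fix $\eps<\delta$ and $\nu\in(\frac12,1)$ such that $\kappa-1+2(1-\nu)(a-\eps)\ge\delta$. Let $\chi$ be a smooth function that equals $1$ on the unit ball and has compact support. For an integer $R\ge2$, put $V_j=\chi(\cdot/R)v_j$. We check \eqref{eq:A} and \eqref{eq:B} with $C_0=2-\kappa$. The block $j=0$ needs no estimate.

\emph{Case {\rm(iii)}.} Since $\kappa>0$, the fields $\sum_{j\le n}V_j$ are bounded uniformly in $n$ and $R$. Both conditions follow from Proposition \ref{prop:all} and \eqref{eq:interp}, outside a null set that depends only on $b$.

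\emph{Cases {\rm(i)} and {\rm(ii)}.} Enumerate the points of $2^{-m}\ZZ^d\cap B(0,2^m)$, $m\ge1$, so that the points of level $m$ have indices $i$ with $\log i\le Cm$. Apply Proposition \ref{prop:adapted} to these constant paths. Given $x$ and $j$, approximate $x$ by a point of level $m\approx(a+1)j+\log_2(2+|x|)$, and use $|DF_j|\le K2^j$. This gives, for every test field,
\[
\Big|\int_s^tF_j(r,x)\dd r\Big|\le K\sqrt{\log(2+|x|)}\;2^{-j(a-\eps)}\tau^{1/2}.
\]
Hence the series $\cT$ converges locally uniformly, and \eqref{eq:A} holds with $L=K\sqrt{\log R}$, where $K$ does not depend on $R$.

Now fix $R$ and use \eqref{eq:interp} with the exponent $H+\frac12$ in place of $\nu$. Since $2Ha\le1$, we have
\[
\kappa+(1-2H)(a-\eps)\ge\kappa+a-1-\eps>0 .
\]
Thus $|\cV^n_{s,t}|\le K\tau^{H+1/2}$ uniformly in $n$. By Lemma \ref{lem:apriori}, $[\Theta^n_{0,\cdot}(x)]_{H+1/2}\le K$ uniformly in $n$ and $x$.

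The trajectories $\Theta^n_{0,\cdot}(x)$ are adapted. Those with $x\in2^{-Mn}\ZZ^d$ in the support of $\chi(\cdot/R)$ can be enumerated with $\log i\le Cn$, and the others contribute nothing. Proposition \ref{prop:adapted} and \eqref{eq:interp} now give \eqref{eq:B}.

\emph{Removing the cutoff.} In all cases Theorem \ref{thm:crit} applies for every $R$. Uniformly in $n$, the trajectories move by at most $K\log R$. In cases (i) and (ii) this follows from Lemma \ref{lem:apriori}, and in case (iii) from the boundedness of the fields. For large $R$, the displacement is below $R/4$, so trajectories issued from $B(0,R/2)$ never see the cutoff. The limiting flows therefore patch together into a flow $\Theta$ of $C^1$ diffeomorphisms of $\RR^d$, whose trajectories solve \eqref{eq:nly}.

Any solution of \eqref{eq:nly} is bounded. It thus solves the truncated equation for large $R$, and is a trajectory of $\Theta$. The flow of \eqref{eq:main} is $\varphi_t\circ\Theta_{s,t}\circ\varphi_s^{-1}$. In cases (i) and (ii) it is adapted, as a limit of adapted flows.
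\end{proof}

\section{Sharpness}\label{sec:sharp}

\begin{theorem}\label{thm:sharp}
Let $d\ge2$ and $H\in(0,\frac12]$, and assume \eqref{eq:lnd}. There is an elliptic $\sigma$ with the following properties.
\begin{enumerate}
\item[(a)] There are a bounded, uniformly continuous drift $b$ and an adapted lift of $W$ such that, almost surely, \eqref{eq:main} has two distinct solutions with $x_0=0$.
\item[(b)] If $H>\frac14$, there is a continuous drift $b\in L^\infty\cC^{1-1/(4H)}$ such that, almost surely, \eqref{eq:main} has two distinct solutions with $x_0=0$ for some lift of $W$.
\end{enumerate}
In both cases the drift is deterministic.
\end{theorem}

Bounded functions belong to $L^\infty\cC^0$. So (a) shows that Theorem \ref{thm:main}(ii) is sharp, and that (iii) is sharp for $H\le\frac14$. Part (b) shows that (iii) is sharp for $H>\frac14$. As in \cite{HR}, we use a rapidly refreshed random drift that acts at one scale at a time. The new element is the control exerted through the area.

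\subsection{Reduction to a scalar equation}

Take $\sigma_2(x)=g(x^1)e_2$ and $\sigma_i=e_i$ for $i\ne2$. Here $g\in C_b^\infty$ satisfies $g\ge\frac14$, and $g(x^1)=1+x^1$ for $|x^1|\le\frac12$. On $\{|x^1|<\frac12\}$, the only nonzero $\sigma_I$ with $|I|\ge2$ is $\sigma_{(1,2)}=e_2$. Fix an adapted lift $\bW$, and put $Y_t=W^2_t+\bW^{12}_{0,t}$. Then $Y_{s,t}=(1+W^1_s)W^2_{s,t}+\bW^{12}_{s,t}$. The usual modulus of continuity of $W$ therefore gives
\begin{equation}\label{eq:modY}
|Y_{s,t}|\le K\tau^H\sqrt{\log(2/\tau)}.
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $b(t,x)=\beta(t,x^2)e_2$ with $\beta$ bounded and uniformly continuous. Let $\eta$ be $2\gamma$-H\"older for every $\gamma<H$, with $\eta_0=0$, and put $y=Y+\eta$. Suppose that
\begin{equation}\label{eq:z}
\dot z_t=\beta(t,y_t+z_t)-\beta(t,y_t)
\end{equation}
has a solution with $z_0=0$ that is nonzero at arbitrarily small times. Then, for some lift of $W$, equation \eqref{eq:main} has two distinct solutions from $0$. This lift can be taken adapted if $\eta$ is adapted.
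\end{lemma}

\begin{proof}
Let $\Lambda_t=\eta_t-\int_0^t\beta(r,y_r)\dd r$. Add $\Lambda_{s,t}(e_1\otimes e_2-e_2\otimes e_1)$ to $\bW^{(2)}_{s,t}$, and use Lemma \ref{lem:ext} to extend the first two levels to a lift $\widetilde\bW$. For a solution $z$ of \eqref{eq:z}, put $x^2=y+z$ and $x^i=W^i$ for $i\ne2$. Then
\[
x^2_{s,t}=(1+x^1_s)W^2_{s,t}+\widetilde\bW^{12}_{s,t}+\int_s^t\beta(r,x^2_r)\dd r .
\]
By \eqref{eq:euler}, $x$ satisfies \eqref{eq:davie} until $|W^1|$ reaches $\frac14$. It extends to $[0,1]$ by Peano's theorem and Remark \ref{rem:davie}. Apply this to the given $z$ and to $z\equiv0$.
\end{proof}

\subsection{The drift and the control}

On the window $[\frac1{n+1},\frac1n]$ we use new parameters: $\lambda=2^n$, $h=(n\lambda)^{-1/H}$, and
\[
\text{(a)}\quad N=1,\ \ \varrho=n^6/\lambda;\qquad\qquad\text{(b)}\quad N=\lfloor n^{-8}h^{-1/2}\rfloor,\ \ \varrho=1 .
\]
In both cases put $\alpha=n^3\sqrt N/(\varrho\lambda)$. For large $n$,
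\begin{equation}\label{eq:param}
N\ge1,\quad\varrho\le1,\quad Nh\le2^{-n},\quad N\sqrt h\le n^{-3}\varrho,\quad\varrho/\lambda\le2n^9(Nh)^{2H}.
\end{equation}
We use only such windows. Fill the window, from the left, with as many \emph{blocks} of length $3Nh$ as possible. Their number $\ell$ satisfies $\ell Nh\asymp n^{-2}$. Divide the middle third of each block into $N$ \emph{cells} $[t_k,t_k+h]$.

Fix $\psi\in C_c^\infty((0,1))$ with $\psi\ge0$ and $\int\psi=1$. Attach a phase $\phi_k$ to each cell, and define
\[
\beta(t,y)=\alpha\,\psi\Big(\frac{t-t_k}h\Big)\cos(\lambda y+\phi_k)\quad\text{on the cell }[t_k,t_k+h],
\]
with $\beta=0$ outside the cells. In case (a), $\alpha=n^{-3}$. In case (b), $\alpha\le n^{-1}(n\lambda)^{1/(4H)}\lambda^{-1}\le\lambda^{-(1-1/(4H))}$. So $\beta$ is bounded and uniformly continuous in both cases, and in case (b) it belongs to $L^\infty\cC^{1-1/(4H)}$.

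For each cell put $U_k=\exp(i\lambda Y_{t_k-h}+i\phi_k)$. For each block put $\varsigma=\operatorname{sgn}\operatorname{Re}\sum_kU_k\in\{-1,1\}$, the sum being over its cells. Let $\eta=-\varrho\varsigma/\lambda$ on the middle third of the block. Let $\eta$ be affine on the other two thirds, and zero at the endpoints of the block and outside the blocks.

By \eqref{eq:param}, $|\eta|\le C_\gamma(Nh)^{2\gamma}$ on each block, so $\eta$ is $2\gamma$-H\"older for every $\gamma<H$. In case (a), $t_k-h$ is the left endpoint of the block. Hence $\eta$ is adapted when the phases are deterministic.

\begin{lemma}\label{lem:pump}
Let the phases be independent, uniform on $[0,2\pi)$ and independent of $W$. Almost surely, for all large $n$, the solution of \eqref{eq:z} with $z_{1/(n+1)}=2^{-n-1}$ satisfies $z_{1/n}\ge2^{-n}$.
\end{lemma}

\begin{proof}
Condition on $W$. The $U_k$ are then independent and uniform on the unit circle. Put
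\[
\zeta_k=\int_{t_k}^{t_k+h}\psi\Big(\frac{t-t_k}h\Big)e^{i\lambda(Y_t-Y_{t_k-h})}\dd t .
\]
By \eqref{eq:modY}, the phase in this integral is at most $Kn^{-1/2}$. So $|\zeta_k-h|\le h/50$ for large $n$.

Let $\xi_l$ be the value of $\lambda z$ after $l$ blocks, so that $\xi_0=\frac12$, and put $\Delta=\alpha\lambda Nh$. By \eqref{eq:param} and the definition of $\alpha$,
\begin{equation}\label{eq:budget}
\ell\Delta^2\le Cn^{-2},\qquad\ell\Delta\varrho N^{-1/2}\ge cn .
\end{equation}
During one block, $\lambda z$ varies by at most $2\Delta$. Freezing it in \eqref{eq:z} gives
\[
\xi_{l+1}-\xi_l=\alpha\lambda\operatorname{Re}\Big[(e^{i\xi_l}-1)\,e^{-i\varrho\varsigma}\sum_kU_k\zeta_k\Big]+e_l,\qquad|e_l|\le2\Delta^2 .
\]
Exchangeability and invariance under complex conjugation give
\[
\EE[\varsigma U_k]=c_N:=N^{-1}\EE\Big|\operatorname{Re}\sum_kU_k\Big|,
\]
and comparing second and fourth moments shows that $c_N\ge cN^{-1/2}$. Since $e^{-i\varrho\varsigma}=\cos\varrho-i\varsigma\sin\varrho$ and $\EE U_k=0$, we can write $\xi_{l+1}-\xi_l=m_l+D_l+e_l$. Here the $D_l$ are martingale differences bounded by $4\Delta$, and
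\[
m_l=\alpha\lambda\,c_N\sin\varrho\;\operatorname{Im}\Big[(e^{i\xi_l}-1)\sum_k\zeta_k\Big].
\]
If $\xi_l\in[\frac14,2]$, the imaginary part is at least $Nh(\sin\xi_l-\frac1{25})\ge Nh/5$. In that case $m_l\ge c\Delta\varrho N^{-1/2}$.

By Doob's inequality and \eqref{eq:budget}, all partial sums of $D_l+e_l$ are at most $\frac1{16}$ in modulus, except with probability $Cn^{-2}$. Almost surely, this bound thus holds for all large $n$. We may also assume that $2\Delta\le\frac12$.

Let $l_0$ be the last index with $\xi_{l_0}\ge\frac32$, and let $l_0=0$ if there is none. If $l_0=\ell$ we are done. Otherwise $\xi_{l_0}\in[\frac12,2]$ and $\xi_l<\frac32$ for $l>l_0$. By induction on $l\ge l_0$, each $\xi_l$ lies in $[\frac14,2]$ and
\[
\xi_l\ge\xi_{l_0}+c(l-l_0)\Delta\varrho N^{-1/2}-\tfrac18 .
\]
If no $\xi_l$ reached $\frac32$, then \eqref{eq:budget} would give $\xi_\ell\ge cn$, which is a contradiction for large $n$. Hence $\xi_\ell\ge\frac32-\frac18>1$.
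\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Fubini's theorem we can fix deterministic phases such that, for almost every $W$, the conclusion of Lemma \ref{lem:pump} holds for all $n\ge n_0(W)$. On each window, \eqref{eq:z} is a scalar equation with a Lipschitz coefficient, so it preserves order. The solution started from $2^{-n-1}$ at time $\frac1{n+1}$ therefore satisfies $z_{1/m}\ge2^{-m}$ for $n_0\le m\le n$.

Extend these solutions as constants back to time $0$. They are uniformly Lipschitz, so a subsequence converges as $n\to\infty$. The limit solves \eqref{eq:z}, with $z_0=0$ and $z_{1/m}\ge2^{-m}$ for all $m\ge n_0$. Lemma \ref{lem:reduction} completes the proof.
\end{proof}

\appendix
\section{Adapted extension of rough paths}\label{app}

The following is a non-anticipating version of the Lyons--Victoir theorem \cite{LV}. The analytic step is a form of the sewing lemma for exponents below one; compare \cite{BZ}. Let $G^k$ be the free nilpotent group of step $k$ over $\RR^d$.

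\begin{lemma}\label{lem:ext}
Let $\bx$ be a path in $G^k$ with $\bx_0=1$, whose increments satisfy \eqref{eq:lift} at levels $1,\dots,k$. Then $\bx$ is the truncation of a lift. If $\bx$ is adapted, the lift can be chosen adapted. If moreover $\bx$ has bounded chaos degree, it can be chosen to be a chaos lift.
\end{lemma}

\begin{proof}
It suffices to add one level. If $(k+1)H>1$, use Lyons' extension. Otherwise fix $\gamma<H$, so that $\mu=(k+1)\gamma<1$. Put $\bx_t=1$ for $t<0$, and let $\hat\bx_t\in G^{k+1}$ be the exponential of $\log\bx_t$. Let $A_{s,t}$ be the component of degree $k+1$ of $\log(\hat\bx_s^{-1}\hat\bx_t)$. By the Campbell--Hausdorff formula, $|A_{s,t}|\le K\tau^\gamma$ and
\begin{equation}\label{eq:dA}
|A_{s,t}-A_{s,u}-A_{u,t}|\le K\tau^{k\gamma}(t-u)^\gamma\qquad(s\le u\le t).
\end{equation}
Define
\[
I_t=\sum_{h\in\{1/2,\,1/4,\dots\}}I^h_t,\qquad I^h_t=\frac1{2h}\int_{t-h}^tA_{r-h,r}\dd r .
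\]
This formula does not involve $\gamma$, and it preserves adaptedness and chaos degree. We claim that $|A_{s,t}-I_{s,t}|\le K\tau^\mu$. Since $I_t$ is central, $\hat\bx_t\exp(-I_t)$ is then the required extension.

Choose a dyadic number $h_0\in[\tau,2\tau)$. By \eqref{eq:dA},
\[
\frac{\mathrm d}{\mathrm dr}I^h_r=\frac{A_{r-h,r}-A_{r-2h,r-h}}{2h}=\frac{A_{r-h,r}}h-\frac{A_{r-2h,r}}{2h}+O(Kh^{\mu-1}).
\]
The sum over $h\ge h_0$ telescopes, and we get
\[
I_{s,t}=\frac1{h_0}\int_s^tA_{r-h_0,r}\dd r+\sum_{h<h_0}I^h_{s,t}+O(K\tau^\mu).
\]
Put $f(r)=A_{s-h_0,r}$. On the right-hand side, replace each $A_{r-h,r}$, $h\le h_0$, by $f(r)-f(r-h)$. By \eqref{eq:dA}, this costs $K\sum_{h\le h_0}\tau^{k\gamma}h^\gamma\le K\tau^\mu$.

With $f^h(t)=h^{-1}\int_{t-h}^tf$, the first term becomes $f^{h_0}(t)-f^{h_0}(s)$, and $I^h$ becomes $f^h-f^{2h}$. The total is $f(t)-f(s)$, which equals $A_{s,t}+O(K\tau^\mu)$ by \eqref{eq:dA}.
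\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ} L. Broux and L. Zambotti. The sewing lemma for $0<\gamma\le1$. \emph{J. Funct. Anal.} 283, 2022.
\bibitem{BLM} O. Butkovsky, K. L\^e and T. Matsuda. Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts. arXiv:2611.16344.
\bibitem{CD} R. Catellier and R. Duboscq. Regularization by noise for rough differential equations driven by Gaussian rough paths. arXiv:2207.04251.
\bibitem{CG} R. Catellier and M. Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126, 2016.
\bibitem{CF} I. Chevyrev and E. Ferrucci. Locality of rough path lifts. arXiv:2606.21049.
\bibitem{CQ} L. Coutin and Z. Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122, 2002.
\bibitem{DG} K. Dareiotis and M. Gerencs\'er. Path-by-path regularisation through multiplicative noise in rough, Young, and ordinary differential equations. arXiv:2207.03476.
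\bibitem{DGLL} K. Dareiotis, M. Gerencs\'er, K. L\^e and C. Ling. Regularisation by Gaussian rough path lifts of fractional Brownian motions. arXiv:2412.01645.
\bibitem{Da07} A. M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, 2007.
\bibitem{Da11} A. M. Davie. Individual path uniqueness of solutions of stochastic differential equations. In \emph{Stochastic Analysis 2010}. Springer, 2011.
\bibitem{DR} A. Debussche and M. Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} 158, 2014.
\bibitem{FH} P. Friz and M. Hairer. \emph{A Course on Rough Paths}. Springer, second edition, 2020.
\bibitem{FV} P. Friz and N. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.
\bibitem{GG} L. Galeati and M. Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. \emph{Forum Math. Sigma} 13, 2025.
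\bibitem{HR} E. Hess-Childs and K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.
\bibitem{Ja} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25, 2020.
\bibitem{Ly} T. Lyons. Differential equations driven by rough signals. \emph{Rev. Mat. Iberoam.} 14, 1998.
\bibitem{LV} T. Lyons and N. Victoir. An extension theorem to rough paths. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24, 2007.
\bibitem{NT} D. Nualart and S. Tindel. A construction of the rough path above fractional Brownian motion using Volterra's representation. \emph{Ann. Probab.} 39, 2011.
\bibitem{RS} S. Riedel and M. Scheutzow. Rough differential equations with unbounded drift term. \emph{J. Differential Equations} 262, 2017.
\bibitem{Rio} E. Rio. Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22, 2009.
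\bibitem{Sh} A. V. Shaposhnikov. Some remarks on Davie's uniqueness theorem. \emph{Proc. Edinb. Math. Soc.} 59, 2016.
\bibitem{Un} J. Unterberger. A rough path over multidimensional fractional Brownian motion with arbitrary Hurst index by Fourier normal ordering. arXiv:0901.4771.
\bibitem{Ve} A. Yu. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Math. USSR Sb.} 39, 1981.
\end{thebibliography}

\end{document}
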